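\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rt}{\mathsf{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SSu}{\operatorname{SS}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\coker}{\operatorname{coker}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
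\title[Localization for arbitrary stability conditions]{Localization theorems for quantized quiver varieties with arbitrary stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the global section functor for a quantized Nakajima quiver variety whose stability condition is not assumed to be generic. The variety may therefore be a singular partial resolution. For every quiver, including wild quivers and quivers with loops, we find all parameters for which the functor is exact. For quivers of finite and affine type, and in two families of wild cases, we find all parameters for which it is an equivalence. The proofs reduce both questions to the existence of quotients of a general module over a preprojective algebra.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Localization for quiver varieties}
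The theorem of Beilinson and Bernstein \cite{BB} has two parts. Taking global sections of twisted $D$-modules on a flag variety is exact for a dominant twist, and it is an equivalence if the twist is also regular. For a singular twist, Backelin and Kremnizer \cite{BKr} recovered an equivalence by passing to a partial resolution of the nilpotent cone.

Losev \cite{L} formulated conjectural analogs of the Beilinson--Bernstein theorem for symplectic resolutions. His main result, \cite[Theorem 5.1.1]{L}, establishes them for smooth quiver varieties of finite and affine type $A$. In this paper we allow arbitrary quivers, singular parameters and partial resolutions.

Let $Q$ be a quiver, possibly with loops, and let $v,w$ be dimension and framing vectors. For any $\theta\in\Z^{Q_0}$ let $X^\theta$ be the corresponding quiver variety. Quantum Hamiltonian reduction at $\lambda\in\C^{Q_0}$, with the symmetrized comoment map, gives a sheaf of algebras $\A^\theta_\lambda$ on $X^\theta$ and an algebra $\A_\lambda$. We use the formulas of \cite[Section 2.3.3]{L}, which make sense for all $\theta$. Our subject is the functor
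$$\Gamma^\theta_\lambda:\Coh(\A_\lambda^\theta)\longrightarrow\A_\lambda\operatorname{-mod}.$$

\subsection{The hyperplanes}
Let $Q^\infty$ be $Q$ with an extra vertex $\infty$ joined to each $i$ by $w_i$ arrows. Put $\alpha=(1,v)$, and extend $\lambda,\theta$ to $\infty$ so that $\lambda\cdot\alpha=\theta\cdot\alpha=0$. We normalize the symmetrized Euler form so that real roots have square $2$, and set
$$N(\gamma)=-(\gamma,\alpha-\gamma).$$
For $\gamma\leqslant v$ this is $w\cdot\gamma-(v-\gamma,\gamma)$. We assume that
\begin{itemize}
\item[($\star$)] $N(\gamma)\geqslant2$ for all $0<\gamma\leqslant v$.
\end{itemize}
By \cite[Theorems 1.2 and 5.6]{CB1}, this says that the preprojective algebra of $Q^\infty$ has a simple module of dimension $\alpha$. It implies that the moment map is flat. For finite or affine $Q$, condition ($\star$) holds whenever the weight determined by $v,w$ is dominant, except for Hilbert schemes of surfaces. These are discussed in Section \ref{SSS_hilb}.

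Let $\Rt$ be the set of positive roots $\gamma\leqslant v$ of $Q$ such that $\alpha-\gamma$ is a root of $Q^\infty$. For imaginary $\gamma\in\Rt$ put $N^+(\gamma)=N(\gamma)$. For real $\gamma\in\Rt$ put $N^+(\gamma)=N(m\gamma)/m$, where $m$ is maximal such that $\alpha-m\gamma$ is a root. The {\it singular hyperplanes} are
$$\lambda\cdot\gamma=\tfrac12N^+(\gamma)-j,\qquad \gamma\in\Rt,\quad j=1,\ldots,N^+(\gamma)-1.$$
For finite and affine $Q$ these are the hyperplanes of \cite[Section 2.5.3]{L}.

If $\theta\cdot\gamma\neq0$, write $\lambda_\gamma=\operatorname{sgn}(\theta\cdot\gamma)\,\lambda\cdot\gamma$. Consider two conditions.
\begin{itemize}
\item[(E)] $\lambda_\gamma\notin-\frac12N(\gamma)-\Z_{\geqslant0}$ for all $\gamma\in\Rt$ with $\theta\cdot\gamma\ne0$.
\item[(L)] $\lambda_\gamma\notin\frac12N^+(\gamma)-\Z_{>0}$ for all $\gamma\in\Rt$ with $\theta\cdot\gamma\neq0$.
\end{itemize}
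Since $N^+(\gamma)\equiv N(\gamma)$ modulo $2$, (L) implies (E).

\subsection{Main results}
\begin{Thm}\label{Thm:exact}
For arbitrary $Q$, $\theta$ and $\lambda$, the functor $\Gamma^\theta_\lambda$ is exact if and only if {\rm(E)} holds.
\end{Thm}

Call $\lambda$ {\it tame} if the form is positive semidefinite on the span of the roots $0<\beta\leqslant v$ with $2\lambda\cdot\beta\in\Z$. If $Q$ is of finite or affine type, every $\lambda$ is tame.

\begin{Thm}\label{Thm:abelian}
For arbitrary $Q$, $\theta$ and $\lambda$, if $\Gamma^\theta_\lambda$ is an equivalence, then {\rm(L)} holds. The converse is true in each of the following cases:
\begin{itemize}
\item[(a)] $\lambda$ is tame and $\theta$ is arbitrary;
\item[(b)] the $\theta_i$, $i\in Q_0$, are all positive or all negative, and $\Rt$ contains all roots $0<\gamma\leqslant v$.
\end{itemize}
\end{Thm}

The condition on $\Rt$ in (b) holds for every quiver when $w\geqslant v$, and for every quiver with one vertex.

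Thus in finite and affine type we obtain, for each $\lambda$, the complete list of partial resolutions on which abelian localization holds. A singular hyperplane through $\lambda$ is no obstruction as long as $\theta$ lies on the parallel wall.

\begin{Cor}\label{Cor:derived}
If $\lambda$ lies on a singular hyperplane, then $\A_\lambda$ has infinite homological dimension. The converse holds if $\lambda$ is tame, or if $Q$ has one vertex.
\end{Cor}

We do not prove that (L) is sufficient in the remaining wild cases. Section \ref{SSS_open} states what is missing.

\subsection{Known results}
The following results all concern generic $\theta$. Besides the type $A$ theorem, Losev proves exactness for regular dominant parameters when a certain tilting bundle has a summand of rank one, \cite[Theorem 1.5.1]{L}. McGerty and Nevins \cite{MN2} give a sufficient condition for exactness for general Hamiltonian reductions; it is not necessary in general. They also show that derived localization is equivalent to finite homological dimension, \cite{MN1}. The conjectures for finite and affine quivers go back to \cite{BL}. The Jordan quiver is treated in \cite{KR,Gies}, and singular parameters for bouquet quivers with $v=2$ are found in \cite{T}.

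For generic $\theta$, our results give Conjectures 1.3.2 and 1.3.4 of \cite{L} in finite and affine type, and so contain \cite[Theorem 5.1.1]{L}.

\subsection{Outline of the proof}
As in \cite{L}, slices reduce the problem to finite dimensional representations. After that our method is different. Section \ref{S_nilp} replaces the relevant twisted $D$-modules by Lusztig sheaves for an auxiliary quiver. Section \ref{S_quot} computes their Hamiltonian reductions by counting quotients of a general presentation in the sense of \cite{DF}. This is a preprojective analog of a theorem of Derksen, Schofield and Weyman \cite{DSW}. Section \ref{S_exist} shows that the required quotients exist, by a variant of Schofield's argument with a general homomorphism \cite{S}. The theorems are proved in Section \ref{S_proofs}.

\section{Preliminaries}
\subsection{Preprojective algebras}
Let $P$ be a quiver with simple roots $\epsilon_i$. Put $d(\gamma)=-\frac12(\gamma,\gamma)$ and $p(\gamma)=1+d(\gamma)$. We use the roots of Kac, so that nonzero multiples of imaginary roots are roots.

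\subsubsection{Modules}
Modules are over the preprojective algebra of $P$. We write $\hom$ and $\ext^1$ for dimensions. A module $V$ is $\theta$-semistable if $\theta\cdot\dim V=0$ and $\theta\cdot\dim W\geqslant0$ for all quotients $W$. Dimensions of families are always dimensions of stacks. By \cite[Lemma 1]{CB2},
\begin{equation}\label{eq:CB}
\ext^1(A,C)=\hom(A,C)+\hom(C,A)-(\dim A,\dim C).
\end{equation}
Hence the extensions with submodule $A$ and quotient $C$ form a stack of dimension
\begin{equation}\label{eq:ext}
\hom(A,C)-(\dim A,\dim C).
\end{equation}

Suppose that $P$ has no loops. The nilpotent modules of dimension $\gamma$ form a stack of pure dimension $d(\gamma)$, see \cite{Lu1}. By a {\it component} we mean an irreducible component $\Lambda$ of such a stack. For general $V\in\Lambda$, the space $T_V\Lambda\subset\Ext^1(V,V)$ is Lagrangian. Counting dimensions with (\ref{eq:ext}) gives the following fact.
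\begin{itemize}
\item[(G)] If a general $V\in\Lambda$ has a submodule $A$ with $\Hom(A,V/A)=0$, then $(A,V/A)$ is general in a product of two components, and $V$ is a general extension.
\end{itemize}

\subsubsection{Subsystems}
\begin{Lem}\label{Lem:roots}
Let $\beta_j$ be positive roots of $P$ with $(\beta_j,\beta_k)\leqslant0$ for $j\ne k$. Let $P'$ have $p(\beta_j)$ loops at $j$ and $-(\beta_j,\beta_k)$ arrows between $j$ and $k$. Then the map $\iota:\epsilon_j\mapsto\beta_j$ preserves the form and sends roots to roots.
\end{Lem}
\begin{proof}
Only imaginary roots need an argument. Recall that a vector is a positive imaginary root exactly when all its Weyl conjugates are positive with connected support. Let $\gamma$ be such a root of $P'$ and let $u\in W(P)$.

Only finitely many positive real roots of $P'$ become negative under $u\iota$. If $u\iota(\epsilon_j)<0$, then composing with the reflection $s_j$ decreases their number. So for some $u'\in W(P')$ all $u\iota u'(\epsilon_j)$ are positive roots. The vector $u'^{-1}\gamma$ is positive with connected support. Hence so is its image $u\iota\gamma$.
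\end{proof}

\subsection{Equivariant $D$-modules}
\subsubsection{Hamiltonian reduction}\label{SSS_red}
For a dimension vector $\beta$ of $P$, let $R$ be the space of representations in which all loops have trace zero. Omitting the traces removes a Weyl algebra as a tensor factor from all algebras and bimodules below, and does not affect the theorems.

Put $\W=R\oplus R^*$, $G=\prod\GL(\beta_i)$ and $D=D(R)$. We use the Bernstein filtration and the symmetrized comoment map $\Phi$. Let $\Cat_\lambda$ be the category of finitely generated $D$-modules on which $\Phi-\lambda$ integrates to $G$. It depends only on the {\it twist} $t=\lambda+\frac12(\beta,\bullet)$ modulo integer vectors. Let $M^\lambda\subset M$ be the subspace on which $\Phi$ acts by $\lambda$. The exact functor $M\mapsto M^\lambda$ is represented by $\mathcal P_\lambda=D/D(\Phi-\lambda)$.

Take $(P,\beta)=(Q^\infty,\alpha)$. We may and will replace $\theta$ by a sufficiently divisible multiple. Then reduction on the semistable locus identifies $\Coh(\A^\theta_\lambda)$ with the quotient of $\Cat_\lambda$ by
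$$\mathcal K=\{M:\ M^{\lambda+n\theta}=0\text{ for }n\gg0\}.$$
For generic $\theta$ see \cite[Section 5]{BPW}. In general it follows in the same way from Serre's theorem for $\mathcal O(\theta)$, applied to associated graded sheaves.

The functor $\Gamma^\theta_\lambda$ is represented by the image of $\mathcal P_\lambda$. So it is exact if $M^\lambda=0$ for all $M\in\mathcal K$. It is an equivalence if this vanishing characterizes $\mathcal K$.

\subsubsection{Nilpotent $D$-modules}
We call $M$ {\it nilpotent} if its singular support $\SSu(M)$ lies in the null cone of $\W$. Then $M$ is holonomic and has finite $G$-multiplicities. Conversely, a simple $M$ with one finite nonzero multiplicity is nilpotent, since it is generated by a finite dimensional $D^G$-stable subspace.

\begin{Lem}\label{Lem:inj}
Let $M$ be simple. If the symbol of $a\in D$ does not vanish identically on $\SSu(M)$, then $a$ acts injectively on $M$.
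\end{Lem}
\begin{proof}
If $am=0$ with $m\neq0$, then $M$ is a quotient of $D/Da$.
\end{proof}

\subsection{Slices}\label{SS_slices}
Let $\Upsilon\subset\alpha^\perp$ be a subspace and let $\zeta\in\Upsilon$ be very general. Let $y=\bigoplus S_j^{n_j}$ be a semisimple module of dimension $\alpha$ over the deformed preprojective algebra with parameter $\zeta$. The {\it slice} at $y$ is given by the quiver of Lemma \ref{Lem:roots} for the roots $\dim S_j$, with dimension vector $(n_j)$. The parameters $\lambda,\theta$ and the function $N$ pull back under $\iota$.

As $\lambda$ varies in a translate of $\Upsilon$ with $\lambda'-\lambda$ fixed, the spaces $T_{\lambda',\lambda}=\Hom(\mathcal P_{\lambda'},\mathcal P_\lambda)$ form a Harish-Chandra bimodule. We use the restriction functor to the slice from \cite[Section 3]{BL}, see also \cite[Section 2.4.4]{L}. It has the following properties.
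\begin{itemize}
\item It is exact and commutes with Tor and Ext.
\item It sends the $T_{\lambda',\lambda}$, with their products, to their analogs for the slice.
\item It kills a bimodule exactly when $y$ is outside its associated variety.
\item If $\Upsilon=0$ and $y$ is general in a component of that variety, then the restriction is finite dimensional.
\end{itemize}

\begin{Lem}\label{Lem:slice}
Suppose that some $M\in\Cat_\lambda$ has $M^\lambda\ne0$ and $M^{\lambda'}=0$. Then, for some slice with $\zeta=0$, a simple nilpotent $D$-module has the same property.
\end{Lem}
\begin{proof}
The ideal $I=T_{\lambda,\lambda'}T_{\lambda',\lambda}\subset\A_\lambda$ kills $M^\lambda$, so it is proper. Restrict to a general point of a component of the associated variety of $\A_\lambda/I$. We may then assume that $\A_\lambda/I$ has a finite dimensional simple module $L$.

The simple quotient $M$ of $\mathcal P_\lambda\otimes_{\A_\lambda}L$ has $M^\lambda=L$, so it is nilpotent. If $M^{\lambda'}$ were nonzero, it would generate $M$, and we would get $IL=L$.
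\end{proof}

\section{Reduction to Lusztig sheaves}\label{S_nilp}
\subsection{Main result}
By {\it Lusztig modules} for a quiver without loops we mean the simple $D$-modules that correspond to the canonical basis, \cite{Lu1,Lu2}.

\begin{Prop}\label{Prop:reduction}
Let $M\in\Cat_\lambda$ be a simple nilpotent $D$-module for $(P,\alpha)$. There is a decomposition $\alpha=\sum k_j\beta_j$ into positive roots such that $(\beta_j,\beta_k)\leqslant0$ for $j\neq k$, and $k_j=1$ for imaginary $\beta_j$, with the following property.

Let $Q'$ be the quiver without loops with $-(\beta_j,\beta_k)$ arrows between $j$ and $k$. There are a Lusztig module $M'$ for $Q'$ of dimension $(k_j)$ and a constant $c>0$ such that
$$\dim M^{\lambda'}=c\dim M'^{\,\iota^*\lambda'}$$
for all $\lambda'\in\alpha^\perp$ congruent to $\lambda$ modulo integer vectors.
\end{Prop}

\subsection{Induction and restriction}
Fix the twist $t$. A cocharacter $\sigma$ of $G$ defines a Levi subgroup $L$, a decomposition $\W=\W_-\oplus\W_0\oplus\W_+$, and Lusztig's induction functor $\Ind$ between twisted equivariant derived categories. We use the self-dual normalization.

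By the decomposition and hard Lefschetz theorems for semisimple holonomic modules \cite{Mo}, $\Ind$ sends a simple holonomic module to a sum of shifted simple modules, with symmetric shifts. The singular support of an induced module consists of extensions of points of the original singular supports. So $\Ind$ preserves nilpotency.

The right adjoint $\Res M$ is, up to a shift, the Koszul complex $M\otimes\Lambda^\bullet\W_+^*$ of the commuting operators $\W_+\subset D$.

\begin{Lem}\label{Lem:res}
If $M$ is nilpotent, then the cohomology of $\Res M$ is finitely generated and nilpotent. It is zero if $\sigma$ is not scalar at a vertex with a loop.
\end{Lem}
\begin{proof}
The operator $\Phi(\sigma)$ is the Euler operator of $\W_-\oplus\W_+$, so it acts on the cohomology by a scalar. Each $\sigma$-weight space of the Koszul cohomology of $\gr M$ is finitely generated over $\C[\W_0]$, and is supported on $\SSu(M)\cap\W_0$. This proves the first claim.

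If $\sigma$ splits a vertex with a loop, then $\W_0^L\neq0$. A Weyl algebra has no nonzero finite dimensional modules, so there are no nonzero nilpotent modules for $L$.
\end{proof}

A simple nilpotent module is {\it cuspidal} if no shift of it is a summand of a module induced from a simple nilpotent module for a proper Levi subgroup. By transitivity, every simple nilpotent module is a summand of an induction of cuspidal ones.

\subsection{Cuspidal modules}
\begin{Prop}\label{Prop:cusp}
Let $C$ be cuspidal of dimension $\beta$.
\begin{enumerate}
\item $\beta$ is a root and $t\cdot\beta\in\Z$. The root is real if its support has no loops.
\item $C$ is the only simple nilpotent module of dimension $\beta$, and $\Ext^*(C,C)=H^*(B\C^\times)$. There are no nonzero nilpotent modules for proper Levi subgroups.
\item If $\beta$ is real, then there is a unique simple module $C^{(k)}$ of dimension $k\beta$, and $\Ext^*(C^{(k)},C^{(k)})=H^*(B\GL_k)$.
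\item There is $c>0$ such that every irreducible $\mathfrak g$-module $U$ with weights in the coset defined by $t$, and with scalars acting by zero, has multiplicity $c\dim U$ in $C$.
\end{enumerate}
\end{Prop}

We first note a consequence of (2). Let $\Lc_{\mathbf j}$ be induced from a sequence of cuspidal modules $C_{j_1},\ldots,C_{j_n}$ of dimensions $\beta_{j_a}$. Put $\langle A,B\rangle=\sum q^r\dim\Ext^r(A,B)$. By (2), only permutations of the blocks contribute to the Mackey filtration of $\Res\Ind$. So the computation of \cite[Chapter 13]{Lu2} gives
\begin{equation}\label{eq:Mackey}
\langle\Lc_{\mathbf i},\Lc_{\mathbf j}\rangle=(1-q^2)^{-n}\sum_{u\mathbf i=\mathbf j}\ \prod_{a<b,\ u(a)>u(b)}q^{-(\beta_{i_a},\beta_{i_b})}.
\end{equation}
All terms have the same parity, so the filtration produces no cancellation.

\begin{proof}[Proof of Proposition \ref{Prop:cusp}]
We use induction on $\beta$.

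{\it Step 1}. We claim that
\begin{itemize}
\item[($*$)] $\SSu(C)$ has $\vartheta$-semistable points for every integral $\vartheta\in\beta^\perp$.
\end{itemize}
The argument is modeled on the complexes of \cite{SV}. Choose a highest weight $\xi$ occurring in $C$ with $|\xi+\rho-n\vartheta|$ minimal. It suffices to bound this minimum independently of $n$, because $\gr C$ is finitely generated.

The coordinates of $\xi+\rho-n\vartheta$ sum to zero. So if its norm is large, there is a large gap between them. Let $\sigma$ be $-1$ on the coordinates above the gap and $0$ on the others. Adding a nonempty sum $s$ of weights of $\W_+$ decreases the norm. By Kostant's theorem, $H_*(\mathfrak n^-,C)_{\xi+s}=0$. Hence the projection $\Res C\to C$ is an isomorphism on $H_*(\mathfrak n^-,\bullet)_\xi$.

By Bott's theorem, the counit $H^0(\Ind\Res C)\to C$ is then nonzero on the $\xi$-isotypic part. So $C$ is a constituent of $\Ind C'$ for a simple constituent $C'$ of $\Res C$. In view of Lemma \ref{Lem:res}, this contradicts cuspidality.

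By Lemma \ref{Lem:inj}, ($*$) implies that the multiplicities in $C$ are invariant under twisting by a finite index sublattice of the integral vectors in $\beta^\perp$. Conversely, ($*$) holds as soon as one representation occurs with all such twists.

{\it Step 2}. Let $e$ be the number of loops in the support of $\beta$. We show that $p(\beta)\leqslant e$.

Take a generic $\vartheta\in\beta^\perp$ and a component $\mathcal N$ of $\SSu(C)$ with semistable points. By Step 1 and Lemma \ref{Lem:inj}, the spaces of semi-invariants of weight $n\vartheta$ on $\mathcal N$ have bounded dimension. So all semistable points of $\mathcal N$ have the same stable factors $S_j$. Their dimensions are proportional to $\beta$, and $p_j:=p(\dim S_j)\geqslant e$.

If some $p_j$ is zero, then $\beta$ is a multiple of a real root and we are done. Otherwise we count dimensions as in \cite[Section 6]{CB3}. Filter a module by repeatedly removing a maximal isotypic quotient $S_j^m$. Let $m_{j,1},m_{j,2},\ldots$ be the successive exponents of $S_j$. The kernel of the map to $S_j^{m_{j,s}}$ has at most $m_{j,s+1}$ independent maps to $S_j$. So (\ref{eq:ext}) gives
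$$\dim[\mathcal N/G]\leqslant d(\beta)+\sum_j\Big(\sum_s m_{j,s}m_{j,s+1}-p_j\sum_sm_{j,s}^2\Big).$$
The $j$th term is at most $-1-(p_j-1)\sum_sm_{j,s}^2$. By Gabber's theorem the left hand side is at least $d(\beta)-e$. Hence there is one stable factor, $p_j=e$, and either $e=1$ or that factor occurs once. In both cases $p(\beta)=e$.

{\it Step 3}. Delete the loops at vertices of dimension $1$. This changes neither $R$ nor $p(\beta)-e$. Suppose that $\beta$ is not supported at one vertex.

There is a vertex $i$ without loops such that $(\beta,\epsilon_i)>0$. Indeed, a vertex $j$ with $e_j\geqslant1$ loops contributes at least $(e_j-1)\beta_j^2+\beta_j/2\geqslant e_j$ to $d(\beta)=-\frac12\sum\beta_j(\beta,\epsilon_j)$. Without such an $i$ we would get $p(\beta)>e$.

By a Fourier transform, make $i$ a sink. Then $R=\Hom(\widetilde V,V_i)\times R'$ with $k=\dim V_i$ and $n=\dim\widetilde V<2k$. The quotient of the surjective locus by $\GL_k$ is $\Gr_k\times R'$, where $\Gr_k$ parameterizes $k$-dimensional quotients of $\widetilde V$.

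We claim that $t_i\notin\Z$. Suppose otherwise. By ($*$), $C$ is nonzero on the surjective locus. Compose the incidence correspondences from $\Gr_k$ to $\Gr_{k-1}$ and back. The resulting smooth variety has dimension $\dim\Gr_k+n-1$, and its fibers over the diagonal are $\mathbb P^{k-1}$. As $2(k-1)\geqslant n-1$, the decomposition theorem shows that a shift of the identity functor is a summand of the composition; compare \cite{W}. Thus $C$ is a summand of an induced complex, and every point of $\SSu(C)$ has a submodule of dimension $\epsilon_i$. This contradicts ($*$).

Since $t_i\notin\Z$, twisted equivariant complexes restrict to zero on the non-surjective strata. The derived category is therefore that of $\Gr_k\times R'$. Viewing $\Gr_k$ as a Grassmannian of subspaces gives an equivalence with the category for $(s_i\beta,s_it)$.

This equivalence preserves the multiplicities of representations that are one-dimensional at $i$, since on both sides they are computed by twisted sections on $\Gr_k$. One of these multiplicities is nonzero by \cite{BB}. So nilpotency and ($*$) are preserved. Iterating, we reach a vector $k\epsilon_i$, and $p-e=(1-e)(1-k^2)\leqslant0$ there.

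{\it Step 4}. If $e=0$, we have reached $D$-modules on $B\GL_k$. If $e>0$, then $k\geqslant2$, so $e=1$. We have then reached $D$-modules on $\mathfrak{sl}_k$ that are supported on the nilpotent cone together with their Fourier transforms. A simple such module is cuspidal in Lusztig's sense. It exists only if $t_i$ has denominator $k$, and then it is unique and clean, see \cite{Lu3,Mi}.

Suppose that $k=1$ or $e=1$. We get (1) and the first part of (2). A nilpotent module for a proper Levi subgroup would, by induction, split $\beta$ into several positive roots on which $t$ is integral. The reflections of Step 3 preserve this class of roots, and $k\epsilon_i$ has no such splitting. This proves (2). The same reflections applied to multiples of $\beta$ prove (3).

If $e=0$ and $k\geqslant2$, the same reflections give a cuspidal module of dimension $\beta/k$. Its $k$th induced power is nonzero by (\ref{eq:Mackey}), so it contains $C$. This case therefore does not occur.

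{\it Step 5}. Let $f(\xi+\rho)$ be the multiplicity of the highest weight $\xi$, extended antisymmetrically. By (2), all the Koszul complexes $\Res C$ are exact. Hence $f$ is killed by the difference operator $\prod_{s}(1-e^s)$, where $s$ runs over the weights of $\W_+$, for each noncentral $\sigma$. The common zeros of these products in the maximal torus are scalar matrices. So $f$ is a polynomial.

The null cone has no nonconstant invariants. Therefore the isotypic components with $|\xi|\leqslant r$ lie in filtration degree $O(r)$. Their total dimension is thus $O(r^{\dim R})$, and $\dim R=\dim G-1$ because $p(\beta)=e$. It follows that $\deg f$ is at most the number of positive roots of $G$. Being antisymmetric, $f$ is a multiple of Weyl's dimension polynomial. This is (4).
\end{proof}

\subsection{Proof of Proposition \ref{Prop:reduction}}
Write $M$ as a summand of some $\Lc_{\mathbf j}$, in which $C_j$ occurs $k_j$ times. Vertices with loops are not split, so $k_j=1$ for imaginary $\beta_j$. For $j\ne k$, formula (\ref{eq:Mackey}) shows that $\Lc_{jk}$ and $\Lc_{kj}$ are simple modules. They have a nonzero Ext in degree $-(\beta_j,\beta_k)$, so this number is nonnegative. The same formula and part (3) of Proposition \ref{Prop:cusp} give $\Lc_{j\ldots j}=[k]!\,C_j^{(k)}$.

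Let $\Lc'_{\mathbf j}$ be the analogous complexes for $Q'$. They also satisfy (\ref{eq:Mackey}). Hence $\Lc'_{\mathbf j}\mapsto\Lc_{\mathbf j}$ defines an isometry $\psi$ of split Grothendieck groups. It is defined over $\Z[q^{\pm1}]$, since monomials in divided powers span the source \cite[Theorem 13.2.11]{Lu2}. It commutes with $q\mapsto q^{-1}$.

Simple modules are orthonormal modulo $q$. As in \cite[Section 14.2]{Lu2}, it follows that $\psi$ sends distinct Lusztig modules to distinct simple modules, up to sign. The signs are positive because the $\Lc_{\mathbf j}$ have nonnegative coefficients. So $M=\psi(M')$ for a Lusztig module $M'$.

The isotypic components of an induced $D$-module are computed by relative Lie algebra cohomology. With a suitable order of the blocks, the terms of the complex come from
$$\Lambda^\bullet(\mathfrak g/\mathfrak l)^*\otimes S(\W_-)\otimes(\det\W_-)^{1/2}\otimes C_{j_1}\otimes\ldots\otimes C_{j_n},$$
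centered in degree zero. By part (4) of Proposition \ref{Prop:cusp}, the Euler characteristic depends only on the characters of the first three factors on the center of $L$. We get, for any representation $U$ of $G$,
\begin{multline}\label{eq:char}
\sum_r(-1)^r\dim(H^r\Lc_{\mathbf j}\otimes U)^{\lambda'}\\
=c\operatorname{CT}\Big[\operatorname{ch}U(z)\prod_az_a^{-\lambda'\cdot\beta_{j_a}}\prod_{a<b}\Big(\frac{z_b-z_a}{\sqrt{z_az_b}}\Big)^{(\beta_{j_a},\beta_{j_b})}\Big].
\end{multline}
Here $c$ is the product of the constants of the $C_{j_a}$, and $\operatorname{CT}$ is the constant term in the region $|z_1|<\ldots<|z_n|$.

The same formula holds for $\Lc'_{\mathbf j}$, with $c=1$. Take $U$ trivial and specialize $\psi$ at $q=-1$. The proposition follows. \qed

\section{Quotients of general presentations}\label{S_quot}
In this section and the next, quivers have no loops. Finite dimensional modules, including quotients, are assumed nilpotent.

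\subsection{Accessible components}
Let $g$ be an integer vector, and put
$$\ell(\gamma)=g\cdot\gamma+d(\gamma).$$
Thus $\ell(\gamma+\gamma')=\ell(\gamma)+\ell(\gamma')-(\gamma,\gamma')$.

Write $g=g^+-g^-$ with $g^\pm\geqslant0$. Let $P_0,P_1$ be the projective modules over the completed preprojective algebra with multiplicities $g^+,g^-$. Let $B=\coker\varphi$ for a very general $\varphi\in\Hom(P_1,P_0)$. Adding a common summand to $P_0$ and $P_1$ does not change $B$. In dimension counts we work modulo a high power of the radical.

For a surjection $f:P_0\to S$, the condition $f\varphi=0$ has codimension $g^-\cdot\dim S$. This gives the following lemma.

\begin{Lem}\label{Lem:count}
The quotients of $B$ lying in a given family $\mathcal F$ of modules of dimension vector $\gamma$ form a set of dimension at most $\dim\mathcal F+g\cdot\gamma$. In particular, $\ell(\dim S)\geqslant0$ for all quotients $S$ of $B$.
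\end{Lem}

Call a component $\Lambda$ {\it $g$-accessible} if $B$ has a quotient in $\Lambda$. The triples $(V,f,\varphi)$ with $V\in\Lambda$, $f$ surjective and $f\varphi=0$ form an irreducible variety. Accessibility means that its projection to $\Hom(P_1,P_0)$ is dominant. In that case the quotient can be taken general in $\Lambda$.

\subsection{The dimension formula}
Let $\lambda\cdot\alpha=0$, and suppose that $g=\lambda+\frac12(\alpha,\bullet)$ is integral. Then
$$\ell(\gamma)=\lambda\cdot\gamma-\tfrac12N(\gamma),\qquad\ell(\alpha)=0.$$
For a component $\Lambda$ of dimension vector $\alpha$, let $q_\Lambda$ be the number of quotients of $B$ in $\Lambda$.

\begin{Prop}\label{Prop:dim}
If $M$ is a Lusztig module with characteristic cycle $\sum m_\Lambda\Lambda$, then $\dim M^\lambda=\sum m_\Lambda q_\Lambda$.
\end{Prop}
\begin{proof}
Let $\widetilde\Lambda$ be the projective variety of quotients of $P_0$ lying in $\Lambda$. Its dimension equals the rank of the bundle $E=\Hom(P_1,V)$. This bundle is generated by the sections $\varphi$, so $q_\Lambda=\int_{\widetilde\Lambda}c_{top}(E)$.

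The module $\gr M$ gives a coherent sheaf $F$ on the union of the $\widetilde\Lambda$, with cycle $\sum m_\Lambda\widetilde\Lambda$. For every integer $r$ we therefore have
$$\sum m_\Lambda q_\Lambda=\sum_j(-1)^j\chi\big(F\otimes\Lambda^jE^*\otimes(\det V)^r\big).$$
By Serre's theorem, for $r\gg0$ the right hand side is
$$\sum_j(-1)^j\dim\big(M\otimes S(\Hom(P_0,V)^*)\otimes\Lambda^jE^*\otimes(\det V)^r\big)^\lambda .$$
This expression is additive in $M$, so it suffices to evaluate it on the complexes $\Lc'_{\mathbf j}$. By (\ref{eq:char}) it equals
$$\frac1{(2\pi i)^n}\oint\prod_az_a^r(z_a-1)^{-g_{j_a}}\prod_{a<b}(z_b-z_a)^{(\epsilon_{j_a},\epsilon_{j_b})}\,dz,$$
where $1<|z_1|<\ldots<|z_n|$.

There are no poles at $z_a=0$. So we may substitute $z_a=1+x_a$ and integrate over nested circles around $x=0$. The form
$$\prod_a x_a^{-g_{j_a}}\prod_{a<b}(x_b-x_a)^{(\epsilon_{j_a},\epsilon_{j_b})}\,dx$$
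is homogeneous of degree $-\ell(\alpha)=0$. Hence $\prod(1+x_a)^r$ may be replaced by $1$. What remains is (\ref{eq:char}) with $U$ trivial.
\end{proof}

\subsection{The polyhedron of a module}
For a module $V$ of dimension $\alpha$, let $\Delta(V)$ be the set of real $x\in\alpha^\perp$ such that
$$x\cdot\dim W\geqslant\tfrac12N(\dim W)\quad\text{for all quotients $W$ of $V$}.$$
By Lemma \ref{Lem:count}, $q_\Lambda>0$ implies $\lambda\in\Delta(V)$ for general $V\in\Lambda$. We now show that only roots are needed to describe $\Delta(V)$.

\begin{Lem}\label{Lem:strict}
Let $g$ be real and let $V\neq0$ have dimension $\gamma$. Suppose that $\ell(\gamma)=0$ and that $\ell>0$ on all proper nonzero quotients of $V$. Then $\gamma$ is an imaginary root or a multiple of a real root.
\end{Lem}
\begin{proof}
The support of $\gamma$ is connected, since $\ell$ is additive on orthogonal vectors. We may assume that it has at least two vertices and that $(\gamma,\epsilon_i)>0$ for some $i$.

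Let $a$ and $b$ be the dimensions of the top and the socle of $V$ at $i$. By (\ref{eq:CB}), $a+b\geqslant(\gamma,\epsilon_i)$. Put $g^*=(\gamma,\bullet)-g$. The hypothesis is symmetric under $(V,g)\leftrightarrow(V^*,g^*)$. It gives $g_i>a$ if $a>0$, and $g_i^*>b$ if $b>0$. So exactly one of $a,b$ is nonzero, and we may assume $b=0$.

Apply the reflection functor of \cite{BK}. It replaces $V_i$ by the cokernel of the outgoing map and gives a module $V'$ of dimension $s_i\gamma<\gamma$. By induction it suffices to check the hypothesis for $(V',s_ig)$.

A nonzero quotient $Y'$ of $V'$ is the reflection of a module $Y$. There is a map $V\to Y$ that is surjective away from $i$. Let $Y_0\neq0$ be its image and let $c$ be the codimension of $Y_0$. Then
$$(\dim Y_0,\epsilon_i)+c=\dim (Y_0)_i-\dim Y'_i\leqslant a,$$
because the incoming map of $Y$ at $i$ factors through $Y_i'$. Hence
$$\ell_{s_ig}(\dim Y')=\ell(\dim Y)\geqslant\ell(\dim Y_0)+c(g_i-a).$$
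This is positive unless $Y=Y_0=V$.
\end{proof}

\begin{Cor}\label{Cor:facets}
Suppose that $\alpha_\infty=1$, that $N(\gamma)>0$ for $0<\gamma<\alpha$, and that $\Delta(V)\ne\varnothing$. Then every facet of $\Delta(V)$ is defined by a quotient of dimension $k\gamma$ or $\alpha-k\gamma$. Here $\gamma$ and $\alpha-k\gamma$ are roots, $\gamma_\infty=0$, and $k=1$ unless $\gamma$ is real.
\end{Cor}
\begin{proof}
Since $N>0$, the polyhedron has nonempty interior. Take a general point $x$ of a facet. The proper nonzero quotients giving equality at $x$ either all have dimensions of the form $k\gamma_0$, or all have dimensions of the form $\alpha-k\gamma_0$, for one vector $\gamma_0$ vanishing at $\infty$.

Choose a maximal chain of such quotients. Lemma \ref{Lem:strict} applies to each successive subquotient, with $g$ shifted by $-(\eta,\bullet)$, where $\eta$ is the dimension of the preceding quotient. One subquotient has dimension $\alpha-k\gamma_0$, and the others have dimensions proportional to $\gamma_0$.
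\end{proof}

\section{Existence of quotients}\label{S_exist}
\subsection{Finite and affine quivers}
\begin{Prop}\label{Prop:tame}
Suppose that the form is positive semidefinite. Let $\Lambda$ be a component such that $\ell\geqslant0$ on all quotients of a general $V\in\Lambda$. Then $\Lambda$ is $g$-accessible.
\end{Prop}

\subsubsection{Preparations}
We may assume that the quiver is connected. We recall the semistable modules whose dimensions are multiples of a primitive root $\beta$, for a stability condition generic in $\beta^\perp$; see \cite{CB2} and \cite[Section 7]{BKT}.
\begin{itemize}
\item If $\beta$ is real, they are the powers of one rigid brick.
\item If $\beta=\delta$, they are the sheaves of finite length on the resolved Kleinian singularity that are supported on the exceptional divisor.
\end{itemize}
Each exceptional curve has the form $\mathbb P\Ext^1(W,W')$ for rigid bricks $W,W'$.

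Sheaves of a given length supported at a given point form an irreducible stack of dimension $-1$, by \cite{Ba}. So, for a general member of a component, every point of the support is general on an exceptional curve. The component is determined by the lengths that occur on each curve.

Let $\T$ be the class of modules all of whose nonzero quotients $W$ have $g\cdot\dim W>0$. Consider two properties of a finitely generated module $K$.
\begin{itemize}
\item[(A)] $\hom(K,S)=g\cdot\dim S$ for all $S\in\T$.
\item[(B)] The quotients of $K$ of dimension $\gamma$ form a set of dimension at most $\ell(\gamma)$.
\end{itemize}
By (A), the functor $\Hom(K,\bullet)$ is exact on short exact sequences in $\T$.

The module $B$ has both properties. Property (B) is Lemma \ref{Lem:count}. If (A) failed for $S$, then $\Hom(P_0,S)\to\Hom(P_1,S)$ would not be surjective. So $S$ would have a nonzero map to the kernel of the Nakayama transform of $\varphi$. Let $\gamma$ be the dimension of the image. The dual of Lemma \ref{Lem:count} gives $-g\cdot\gamma+d(\gamma)\geqslant0$. This is impossible, since $g\cdot\gamma>0$ and $d(\gamma)\leqslant0$.

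\subsubsection{General homomorphisms}
\begin{Lem}\label{Lem:Schofield}
Let $K$ satisfy {\rm(A)} and {\rm(B)}. Let $V\in\T$ be general in a component, and suppose that a general $h:K\to V$ is not surjective. Then one of the following holds.
\begin{enumerate}
\item $\coker h$ surjects onto a rigid brick $W$, and every map $K\to W$ factors through $h$.
\item $\coker h$ surjects onto a general point of an exceptional curve. For a general point $W$ of this curve, chosen after $(V,h)$, every map $K\to W$ factors through $h$.
\end{enumerate}
\end{Lem}
\begin{proof}
Consider pairs $(S,h:K\to S)$ with $\dim S=\gamma$ and $\coker h\in\T$. We claim that they form a stack of dimension at most $\ell(\gamma)$. Let $I$ be the image and $C$ the cokernel, of dimensions $\gamma'$ and $\gamma''$. Then $\hom(I,C)\leqslant\hom(K,C)=g\cdot\gamma''$. By (B) and (\ref{eq:ext}), the dimension is at most
$$\ell(\gamma')+d(\gamma'')+g\cdot\gamma''-(\gamma',\gamma'')=\ell(\gamma).$$

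Choose a generic positive vector $\kappa$ and use the slope $g\cdot\gamma/\kappa\cdot\gamma$. Let $C_0$ be the Harder--Narasimhan quotient of $\coker h$ of least slope. Its dimension is a multiple of a root. Put $V_1=\ker(V\to C_0)$ and $C_1=V_1/h(K)$. Then $C_1\in\T$ and $\Hom(C_1,C_0)=0$. So the map
\begin{equation}\label{eq:restr}
\Hom(V_1,C_0)\longrightarrow\Hom(K,C_0)
\end{equation}
is injective.

By (A), the pairs $(V,h)$ form a stack of dimension $\ell(\dim V)$. By (\ref{eq:ext}) and the first paragraph, this dimension is at most
$$\ell(\dim V_1)+d(\dim C_0)+\hom(V_1,C_0)-(\dim V_1,\dim C_0)\leqslant\ell(\dim V).$$
So we have equalities. Thus (\ref{eq:restr}) is bijective, and $C_0$ is general in a component and independent of $(V_1,h)$.

Let $W$ be a stable quotient of $C_0$ of the same slope. Every map $K\to W$ lifts to $C_0$, and so factors through $V_1$. If $W$ is rigid, then $\Ext^1(C_0,W)=0$, so maps $V_1\to W$ extend to $V$. This is (1).

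Otherwise $W$ is a general point of an exceptional curve. By independence, the factorization through $V_1$ holds for all general points $W$ of this curve. Away from the support of $C_0$ we again have $\Ext^1(C_0,W)=0$. This is (2).
\end{proof}

\begin{Lem}\label{Lem:onto}
Let $K$ satisfy {\rm(A)} and {\rm(B)}. Let $V\in\T$ be general in a component, with $\ell\geqslant0$ on all its quotients. Then a general $h:K\to V$ is surjective.
\end{Lem}
\begin{proof}
Suppose not. Among the bricks and curves that satisfy the conclusion of Lemma \ref{Lem:Schofield} for $h$, choose one with $\dim W$ minimal. Put $a=g\cdot\dim W>0$.

Let $W_1,W_2,\ldots$ be copies of $W$ in the rigid case, and independent general points of the curve otherwise. Each sum $W_1\oplus\ldots\oplus W_r$ is general in a component. A general map $h'$ from $K$ to this sum factors through $h$. So there is a least $r$ for which $h'$ is not surjective, and then $\coker h'$ is a quotient of $W_r$.

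Apply Lemma \ref{Lem:Schofield} to $h'$. The resulting brick or curve also satisfies the conclusion for $h$. By minimality, $\coker h'=W_r$. So the last coordinate of $h'$ factors through the preceding ones. For a curve this is impossible, since there are no maps between distinct points. Thus $W$ is rigid and $r>a$, which means that $K$ surjects onto $W^a$.

This surjection factors through $h$. Together with $V\to\coker h\to W$, it gives a surjection $V\to W^{a+1}$. But $\ell((a+1)\dim W)=-(a+1)<0$.
\end{proof}

\subsubsection{Proof of Proposition \ref{Prop:tame}}
If $V\in\T$, apply Lemma \ref{Lem:onto} to $B$. Suppose that $V\notin\T$. Every quotient dimension $\gamma$ satisfies $g\cdot\gamma\geqslant\frac12(\gamma,\gamma)\geqslant0$. So the quiver is affine and $g\cdot\delta=0$. There is an exact sequence
$$0\to V_+\to V\to V_0\to0$$
with $V_+\in\T$ and $V_0$ semistable for $g$, and (G) applies to it.

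{\it Step 1}. The $g$-stable quotients of $V_0$ have dimension $\delta$, because $\ell\geqslant0$. By (\ref{eq:CB}), they have no extensions with other $g$-stable modules. So all stable factors of $V_0$ have dimension $\delta$. Perturbing $g$ generically in $\delta^\perp$, we view $V_0$ as a sheaf on the surface.

Suppose that its support has $n>0$ points on the curve $\mathbb P\Ext^1(W,W')$. Then $V$ surjects onto $W^n$, so $n\leqslant g\cdot\dim W$.

{\it Step 2}. The modules $S$ on this curve are $g$-semistable. The determinant of $\Hom(P_0,S)\to\Hom(P_1,S)$ has degree $g\cdot\dim W$ on the curve. By Lemma \ref{Lem:count}, any nonzero map $B\to S$ is surjective and unique up to a scalar, and $S$ is general. The zeros of the determinant are simple by generic smoothness. So $B$ has at least $n$ distinct quotients on the curve.

Let $E\neq0$ be a quotient of $B$ supported at such a point $S$. Then $\ext^1(E,S)\geqslant2$, while $\ext^1(B,S)\leqslant1$. So $\ker(B\to E)$ has a nonzero map to $S$. This map is surjective by Lemma \ref{Lem:count}. Thus $B$ has quotients of every length supported at $S$.

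By the same lemma, $B$ surjects onto any sum of such quotients with distinct supports. We conclude that the component of $V_0$ is accessible.

{\it Step 3}. Put $K=\ker(B\to V_0)$. It satisfies (B), because $\ell(\gamma+\delta)=\ell(\gamma)$. For $S\in\T$ we have $\Hom(S,V_0)=0$ and an exact sequence
$$0\to\Hom(V_0,S)\to\Hom(B,S)\to\Hom(K,S)\to\Ext^1(V_0,S)\to0.$$
So (A) follows from (\ref{eq:CB}).

The function $\ell$ is nonnegative on the quotients of $V_+$. By Lemma \ref{Lem:onto}, a general map $K\to V_+$ is surjective. Its image in $\Ext^1(V_0,V_+)$ is general. The pushout is therefore a quotient of $B$ lying in $\Lambda$. \qed

\subsection{Adding the framing}
Let $\alpha_\infty=1$ and $\ell(\alpha)=0$, and put $g^*=(\alpha,\bullet)-g$. Let $V$ be general in a component $\Lambda$ of dimension vector $\alpha$. Let $V^q$ be its largest quotient vanishing at $\infty$, and $V^s$ its largest submodule vanishing at $\infty$. By (G), both are general in components for the quiver with $\infty$ removed.

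\begin{Prop}\label{Prop:glue}
If the component of $V^q$ is $g$-accessible and the component of $(V^s)^*$ is $g^*$-accessible, then $q_\Lambda>0$.
\end{Prop}
\begin{proof}
Adding vertices of dimension zero, we may assume that the preprojective algebra is 2-Calabi--Yau. Consider data $(f,\varphi)$ with $f:P_0\to V$ surjective and $f\varphi=0$. Let $\widetilde T\subset\Hom(\ker f,V)$ be the preimage of $T_V\Lambda$. This is the tangent space to $\widetilde\Lambda$. We must find data of class $g$ for which
$$\partial:\widetilde T\to\Hom(P_1,V),\qquad\psi\mapsto\psi\varphi,$$
is bijective. In the first two steps the class is prescribed only away from $\infty$.

{\it Step 1}. There are data with $\partial$ surjective. By generic smoothness this is true for $V^q$. Lift those data to $V$. Add a generator mapping onto $V_\infty$, and use it to correct $\varphi$ so that $f\varphi=0$.

The kernel $V'$ of $V\to V^q$ is spanned by the images of $V_\infty$ under finitely many paths. For every relation and every such path ending at its vertex, add a generator at $\infty$ killed by $f$. Add the image of this generator under the path to the relation. Then the image of $\partial$ contains $\Hom(P_1,V')$, so $\partial$ is surjective.

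{\it Step 2}. There are data with $\partial$ injective. Data give a triangle $K^\bullet\to B^\bullet\to V$, where $B^\bullet=[P_1\to P_0]$ and $K^\bullet=[P_1\to\ker f]$ are isomorphic to two-term complexes of projectives. Conversely, every such triangle gives data.

The cokernel of $\partial$ is that of $T_V\Lambda\to\Hom(B^\bullet,V[1])$. Since $T_V\Lambda$ is Lagrangian, the kernel of $\partial$ is dual to the cokernel of $T_V\Lambda\to\Hom(V,K^\bullet[2])$. Duality interchanges these two maps, and replaces $(V,g)$ by $(V^*,g^*)$. So the claim follows from Step 1 for $V^*$.

{\it Step 3}. Discard all relations at $\infty$. They impose no condition on maps with values in $V^s$. So the data of Step 2 now satisfy $\ker\partial\cap\Hom(\ker f,V^s)=0$, while those of Step 1 still have $\partial$ surjective.

Both properties are open. They are preserved by adding generators at $\infty$, or common summands of $P_0$ and $P_1$. As the space of data is irreducible, both hold for general data with $P_0,P_1$ large.

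Let $g_\infty+m$ be the number of generators at $\infty$. Then $\dim\ker\partial=m$, because $\ell(\alpha)=0$. Every nonzero $\psi\in\ker\partial$ is nonzero on $(\ker f)_\infty$. Hence adding $m$ general relations at $\infty$ makes $\partial$ bijective.
\end{proof}

\section{Proofs of the main results}\label{S_proofs}
\subsection{Sufficiency}\label{SS_suff}
Here we only use that $N(\gamma)>0$ for $0<\gamma\leqslant v$. By Section \ref{SSS_red}, it is enough to prove the following for all $M\in\Cat_\lambda$ and $n\geqslant0$.
\begin{itemize}
\item[(i)] Under (E), $M^\lambda\neq0$ implies $M^{\lambda+n\theta}\neq0$.
\item[(ii)] Under (L) together with (a) or (b), $M^{\lambda+n\theta}\ne0$ implies $M^\lambda\ne0$.
\end{itemize}

{\it Step 1}. By Lemma \ref{Lem:slice} and Proposition \ref{Prop:reduction}, we may take $M$ to be a Lusztig module for a quiver $Q'$. This quiver comes with a map $\iota$ from its root lattice to that of $Q^\infty$. Only finitely many triples $(Q',\iota,M)$ occur.

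We keep the notation $\alpha,\lambda,\theta$ for $Q'$. There is a unique vertex $\infty$ lying over $\infty$, and it has dimension $1$. The loops that were omitted from $Q'$ sit at vertices of dimension $1$, so $N(\gamma)=N(\iota\gamma)$ for $0\leqslant\gamma\leqslant\alpha$. The vector $g$ is integral, since otherwise all spaces in (i) and (ii) are zero.

Let $V$ be a module with $\Delta(V)\ne\varnothing$. Consider a facet, defined by a quotient of dimension $\eta=k\gamma$ or $\eta=\alpha-k\gamma$ as in Corollary \ref{Cor:facets}. Adding loops to a quiver preserves roots, and root strings are unbroken. So Lemma \ref{Lem:roots} gives $\iota\gamma\in\Rt$ and
$$N(\iota\gamma)\leqslant N(k\gamma)/k\leqslant N^+(\iota\gamma).$$
These three numbers have the same parity. Moreover,
$$\ell(\eta)/k=\pm\lambda\cdot\gamma-N(k\gamma)/2k$$
is an integer. We conclude:
\begin{itemize}
\item if (E) holds and $\ell(\eta)\geqslant0$, then $\theta\cdot\eta\geqslant0$;
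\item if (L) holds and $\theta\cdot\eta>0$, then $\ell(\eta)\geqslant0$.
\end{itemize}

{\it Step 2}. We prove (i). By Proposition \ref{Prop:dim}, $q_\Lambda>0$ for some component $\Lambda$ of $\SSu(M)$. So $\lambda\in\Delta(V)$ for general $V\in\Lambda$. By Step 1, $\theta$ lies in the recession cone of $\Delta(V)$. This means that $V$ is $\theta$-semistable.

As $\theta$ is sufficiently divisible, some semi-invariant of weight $\theta$ is nonzero on $\Lambda$. By Lemma \ref{Lem:inj}, the $n$th power of a lift of this semi-invariant embeds $M^\lambda$ into $M^{\lambda+n\theta}$.

{\it Step 3}. We prove (ii). Now $\lambda+n\theta\in\Delta(V)$ for a general point $V$ of some component $\Lambda$ of $\SSu(M)$. A facet inequality violated by $\lambda$ would have $\theta\cdot\eta>0$, contrary to Step 1. So $\lambda\in\Delta(V)$. Thus $\ell_g\geqslant0$ on the quotients of $V^q$, and $\ell_{g^*}\geqslant0$ on the quotients of $(V^s)^*$.

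In case (a), each vertex $j\neq\infty$ has $2\lambda\cdot\iota\epsilon_j\in\Z$. So the form of $Q'$ with $\infty$ removed is positive semidefinite. Proposition \ref{Prop:tame} applies to both modules.

In case (b) we may assume by duality that $\theta_i>0$ for $i\ne\infty$. By Step 2, $V$ is $\theta$-semistable, so $V^s=0$. For $j\neq\infty$ we have $\iota\epsilon_j\in\Rt$, so (L) gives $g_j>0$. The top of $V^q$ at $j$ has dimension at most $g_j$, because $\ell\geqslant0$. Hence $V^q$ is a quotient of the projective module of class $g$.

In both cases $q_\Lambda>0$ by Proposition \ref{Prop:glue}. So $M^\lambda\neq0$ by Proposition \ref{Prop:dim}. \qed

\subsection{Necessity}
The next lemma extends \cite[Corollary 2.4.9]{L}.

\begin{Lem}\label{Lem:inherit}
Suppose that the moment map is flat. If $\Gamma^\theta_\lambda$ is exact, or an equivalence, then the same is true for every slice.
\end{Lem}
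\begin{proof}
For large $n$, condition (E) holds at $\lambda+n\theta$. By Section \ref{SS_suff}, the nonvanishing of $M^{\lambda+n\theta}$ is then monotone in $n$. So it stabilizes for the finitely many Lusztig modules involved. Hence $\Coh(\A^\theta_\lambda)\cong\A_{\lambda'}\operatorname{-mod}$ for $\lambda'=\lambda+n\theta$ with $n\gg0$. The same holds for the slice.

Under this equivalence $\Gamma^\theta_\lambda$ becomes $\Hom(T,\bullet)$, where $T=T_{\lambda',\lambda}$. So it is exact if and only if $T$ is projective, and an equivalence if and only if $T$ is a projective generator.

Let $\lambda$ vary in $\lambda+\Upsilon$. The family $T$ is flat. Put $T^\vee=\Hom(T,\A_{\lambda'})$. Consider the Harish-Chandra bimodules $\Ext^{>0}(T,\A_{\lambda'})$ and the cokernels of
$$T^\vee\otimes T\to\End(T)^{opp}=\A_\lambda,\qquad T\otimes T^\vee\to\A_{\lambda'}.$$
Only finitely many of them are nonzero, because $\gr\A_{\lambda'}$ is Gorenstein. Their supports in $\lambda+\Upsilon$ are closed, \cite[Lemma 2.4.2]{L}.

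Suppose that $T$ is projective at $\lambda$. By descending induction, the higher Ext's vanish near $\lambda$. So $T^\vee$ commutes with specialization there, and the first cokernel has proper support. By the same lemma of \cite{L}, its associated variety has no points over a general $\zeta\in\Upsilon$. So it restricts to zero on the slice, and $T$ is projective for the slice. The second cokernel is treated in the same way.
\end{proof}

Let $\gamma\in\Rt$ with $\theta\cdot\gamma\ne0$, and write $\gamma=k\beta$ with $\beta$ primitive. Let $m$ be maximal such that $\alpha-m\beta$ is a root. For very general $\zeta\in\beta^\perp$ there are simple modules of dimensions $\beta$ and $\alpha-m\beta$, by \cite[Theorem 1.2]{CB1}. They give a slice whose quiver has one vertex with $p(\beta)$ loops. It has dimension $m$, framing $r=N(m\beta)/m$ and parameter $\lambda\cdot\beta$.

By Lemma \ref{Lem:inherit}, it suffices to check the conditions for $\gamma$ on this slice. We may assume that $\theta\cdot\beta>0$.

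We use the following observation. On $T^*\Gr(m,r)$, the line bundle $\mathcal O(j)$ on the zero section is a module with parameter $j+r/2$. It has no sections if $j<0$. For $m=1$ it has higher cohomology if $j\leqslant-r$.

{\it The case $p(\beta)=0$}. The slice is $T^*\Gr(m,N^+(\gamma))$. It has a further slice $T^*\mathbb P^{N(\gamma)-1}$. The first shows that (L) is necessary for an equivalence. The second shows that (E) is necessary for exactness.

{\it The case $p(\beta)=1$}. The slice is a Gieseker variety, with $r\geqslant2$ by ($\star$), and $N(\gamma)=kr$. By \cite[Theorem 1.1]{Gies}, abelian localization fails when $\lambda\cdot\beta-r/2\in\frac1k\Z_{<0}$. This gives (L).

If this number is at most $-r$, the same theorem says that the homological dimension is finite. Then $R\Gamma$ is an equivalence by \cite{MN1}, so $\Gamma$ cannot be exact. This gives (E).

{\it The case $p(\beta)>1$}. By \cite[Theorem 5.6]{CB1}, there are simple unframed modules of every dimension. There is also a simple framed module of dimension $m-k$, unless $m-k=r=1$. Outside this exception, the simple modules of dimensions $k$ and $m-k$ give the slice $T^*\mathbb P^{N(\gamma)-1}$.

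In the exceptional case, first pass to the slice at a sum of three simple modules: the framing module and unframed modules of dimensions $1$ and $k$. Then take $\zeta$ orthogonal to the last of these. This gives $T^*\mathbb P^{N(\gamma)-1}$ again. So both conditions are necessary.

This completes the proofs of Theorems \ref{Thm:exact} and \ref{Thm:abelian}. \qed

\subsection{Proof of Corollary \ref{Cor:derived}}
Choose a generic $\theta$ such that $\operatorname{Re}\lambda_\gamma\geqslant0$ for all $\gamma\in\Rt$. Then (E) holds, so $\Gamma^\theta_\lambda$ is exact. By \cite[Theorem 1.1]{MN1}, $\A_\lambda$ has finite homological dimension if and only if $\Gamma^\theta_\lambda$ is an equivalence. For this $\theta$, condition (L) says exactly that $\lambda$ lies on no singular hyperplane. Now apply Theorem \ref{Thm:abelian}. \qed

\subsection{Remarks}
\subsubsection{Hilbert schemes}\label{SSS_hilb}
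Let $Q$ be affine, with $v=n\delta$ and $w\cdot\delta=1$. Then $N(\delta)=1$, so ($\star$) fails, but $N$ is positive. In this situation the proofs above use ($\star$) only to get $r\geqslant2$ in the case $p(\beta)=1$. For $r=1$ that case is still valid when $\lambda\cdot\delta\notin\frac12+\Z$, see \cite{KR}. So both theorems hold for such $\lambda$.

No singular hyperplane parallel to $\delta^\perp$ has $\lambda\cdot\delta\in\frac12+\Z$. Hence Corollary \ref{Cor:derived} holds for all $\lambda$. Together with \cite[Theorem 1.5.1]{L}, this gives Conjectures 1.3.2 and 1.3.4 of \cite{L} for Hilbert schemes as well.

\subsubsection{The remaining wild cases}\label{SSS_open}
Tameness enters only through Proposition \ref{Prop:tame}. If that proposition holds for all quivers without loops, then (L) is sufficient for all $Q$, $\theta$ and $\lambda$. We have not been able to prove this. Applied to the zero section for an acyclic quiver, it would imply, by Proposition \ref{Prop:dim}, the saturation theorem of Derksen and Weyman \cite{DW}.

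\end{document}
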